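\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\LL}{\mc{L}}
\newcommand{\KK}{\mc{K}}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Sd}{Sd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\title{Quasi-isometric rigidity of the mapping class group of the plane minus a Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
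\maketitle

\begin{abstract}
Schaffer-Cohen showed that the mapping class group of the plane minus a Cantor set is quasi-isometric to Bavard's loop graph. We find all the quasi-isometries of these two spaces: each lies at bounded distance from a unique extended mapping class. It follows that any Polish group quasi-isometric to this mapping class group admits a continuous homomorphism to the extended mapping class group which is itself a quasi-isometry. The proof recognizes finite-type subsurfaces in the large-scale geometry by the dimension of the spheres that link them.
\end{abstract}

\section{Introduction}

In this paper $\Sigma$ is the plane with a Cantor set removed. We write $\MCG^\pm(\Sigma)$ for the group of isotopy classes of homeomorphisms of $\Sigma$, and $\MCG(\Sigma)$ for its orientation-preserving subgroup. These are \emph{big} mapping class groups: they are uncountable and carry a natural Polish topology. For $K\ge1$, a map $\phi$ of metric spaces is a \emph{$K$-quasi-isometry} if there is a map $\psi$ in the other direction such that both maps send points at distance $d$ to points at distance at most $Kd+K$, and both composites are within $K$ of the identity. The quasi-isometries from a space to itself, taken up to bounded distance, form its \emph{quasi-isometry group}.

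A central question about any group is how much of it can be recovered from its large-scale geometry. For finite-type surfaces the answer is essentially everything. Apart from a few small cases, each quasi-isometry of the mapping class group is close to one given by an extended mapping class, by Behrstock, Kleiner, Minsky, and Mosher \cite{bkmm} and Hamenst\"adt \cite{ham}. Rafi and Schleimer \cite{rs} deduced the same for the curve graph.

The work of Rosendal \cite{rosendal} and of Mann and Rafi \cite{mr} gives many big mapping class groups a well-defined quasi-isometry type, so the question makes sense for them too. Schaffer-Cohen \cite{sc} identified this type for $\Sigma$: the group $\MCG(\Sigma)$ is quasi-isometric to the \emph{loop graph} $\LL$, which Bavard \cite{bavard} had shown to be hyperbolic. Since then, Kopreski and Shaji \cite{ks} have built graph models for other surfaces and computed asymptotic dimensions, and Bar-Natan and Verberne \cite{bv} have determined which stable surfaces have hyperbolic mapping class groups. The quasi-isometries themselves have remained out of reach. Their classification problem appears on the new Kirby list (see the discussion of Problem 2.46(b) in \cite{dhl}), and we know of no published computation of the quasi-isometry group of an unbounded big mapping class group.

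We carry out this computation for $\Sigma$. The automorphisms of $\LL$ are known to be extended mapping classes \cite{sc-aut}; we show that, up to bounded error, so are its quasi-isometries.

\begin{named}{Theorem \ref{main}}
For every $K$ there is a constant $D$ such that every $K$-quasi-isometry $\phi\colon\LL\to\LL$ is within distance $D$ of an element of $\MCG^\pm(\Sigma)$. No other element is at bounded distance from $\phi$.
\end{named}

Thus $\MCG^\pm(\Sigma)$ is the quasi-isometry group of the loop graph, of the ray graph, and of $\MCG(\Sigma)$; see Corollary \ref{qigroup}. The theorem also constrains every group with the same geometry.

\begin{named}{Corollary \ref{polish}}
Let $H$ be a Polish group with a coarsely bounded generating set. If $H$ is quasi-isometric to $\MCG(\Sigma)$, then there is a continuous homomorphism $H\to\MCG^\pm(\Sigma)$ that is a quasi-isometry. In particular its kernel is coarsely bounded.
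\end{named}

The finite-type proofs rest on top-dimensional flats, of which a hyperbolic group has none. Our argument does not use the finite-type rigidity theorems. It does use the Cantor set in an essential way, and we make no claim about translatable surfaces or about the other surfaces in \cite{bv}.

An example shows the main idea. Let $P\subseteq\Sigma$ be the complement of three disjoint disks covering the Cantor set. The loops in $P$ span a Farey graph $\LL(P)$. A loop far from $\LL(P)$ enters one of the three disks first, and twists some number of times about its boundary. Choosing two amounts of twisting for each disk gives six directions leading away from $\LL(P)$, and these span an octahedral $2$-sphere. The size of this sphere does not depend on the twisting, nor does the cost of sliding it along a given path in $\LL(P)$. But the cost of filling it without approaching $\LL(P)$ tends to infinity with the twisting. All of this is preserved by quasi-isometries. With $k$ disks we get a $(k-1)$-sphere, and the heart of the paper is a converse: such spheres cannot slide along a geodesic unless it lies in the complement of at most $k$ disks. This gives Theorem \ref{witnesses}, which says that quasi-isometries permute the subgraphs $\LL(P)$.

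Two older ideas lie behind this. Rafi and Schleimer \cite{rs} detect subsurface projections by the lengths of paths that avoid a ball, and our spheres are a higher-dimensional version of their paths. Recognizing special subsets by homology goes back to Kleiner and Leeb \cite{kl}, and is also central to \cite{bkmm}.

The paper is organized as follows. Section \ref{prelim} recalls what we need about loops and the boundary of $\LL$, and Section \ref{supports} attaches a subsurface to each boundary point of finite type. Section \ref{coloring} shows that directions lying in small subsurfaces form a finite-dimensional set. Section \ref{pushing} shows that certain chains can be pushed off any finite-dimensional set, with control on their size. Section \ref{linking} constructs the linking spheres, and Section \ref{collapsing} provides a way to fill them. The theorems are proved in Section \ref{rigidity}.

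\section{Preliminaries}\label{prelim}

The constants implied by the notation $O(\cdot)$ are always universal.

\subsection{Loops and witnesses}

We view $\Sigma$ as $S^2\setminus(C\cup\{\infty\})$, with $C$ a Cantor set, and fix a complete hyperbolic metric of the first kind. The point $\infty$ is a cusp. It has a neighborhood that a simple geodesic can enter only by running straight to $\infty$.

A \emph{loop} is an isotopy class of embedded lines with both ends at $\infty$ and with points of $C$ on both sides. The loops are the vertices of $\LL$, and two are adjacent if they have disjoint representatives. We fix an orientation on each loop and, unless we say otherwise, identify it with its geodesic representative.

\begin{fact}[From \cite{bavard} and \cite{sc}]\label{model}
The graph $\LL$ is connected, hyperbolic, and quasi-isometric to the ray graph. The group $\MCG(\Sigma)$ has a coarsely bounded generating set, and its orbit maps to $\LL$ are quasi-isometries.
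\end{fact}

\begin{fact}[From \cite{bdr,hmv,hmv2}]\label{ivanov}
Every automorphism of the curve graph of $\Sigma$ is induced by a unique element of $\MCG^\pm(\Sigma)$.
\end{fact}

\begin{defn}
A \emph{disk} is a closed disk in $S^2\setminus\{\infty\}$, with boundary in $\Sigma$, that meets $C$ in a nonempty proper subset. A \emph{holed subsurface} $W$ is obtained from $\Sigma$ by deleting the interiors of finitely many disjoint disks, its \emph{holes}. It is a \emph{witness} if its holes cover $C$. We write $|W|$ for the number of holes and $\LL(W)$ for the set of loops in $W$.
\end{defn}

We consider these objects up to isotopy. Taking boundaries identifies disks with vertices of the curve graph. A witness properly contained in another has fewer holes.

A \emph{stem} of $W$ is an isotopy class of arcs in $W$ from $\infty$ to $\partial W$, with the endpoint free to slide. Let $\mc A(W)$ be the graph of stems and loops of $W$, with edges given by disjointness, and let $\mc R(W)$ be the flag complex spanned by the stems. For a loop $y$, let $\rho_W(y)\in\mc A(W)$ be the part of $y$ before it first meets $\partial W$, the two being in minimal position. The same definition gives a map $\rho_W\colon\mc A(W')\to\mc A(W)$ when each hole of $W'$ lies in a hole of $W$. These maps are $1$-Lipschitz, and $\rho_W\rho_{W'}=\rho_W$.

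The \emph{hat} $\hat\alpha$ of a stem $\alpha$ is the loop bounding a thin neighborhood of $\alpha$ and the hole on which it ends. A loop is its own hat. The hat map $\mc A(W)\to\LL$ is $2$-Lipschitz. Indeed, adjacent vertices have disjoint hats unless they are stems ending on the same hole. In that case their union with the hole has a complementary region meeting $C$, and this region contains a loop disjoint from both hats.

\subsection{Unicorn paths and the boundary}

A \emph{unicorn loop} of two loops is an embedded loop made of an initial segment of each. Fix a \emph{base loop} $o$, parametrized by $\mathbb R$, and put $\beta_t=o(-\infty,t]$. For a simple geodesic $y$ leaving $\infty$, let $e_t(y)$ be the initial segment of $y$ up to its first point on $\beta_t$. Let $y_t$ be the unicorn loop that follows $e_t(y)$ and returns along $\beta_t$. If $y$ misses $\beta_t$, put $e_t(y)=y_t=y$.

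\begin{fact}[From \cite{hpw}; see \cite{bw} for $\LL$]\label{unicorn}
There is a universal $\delta$ such that every unicorn loop of loops $y$ and $o$ is within $\delta$ of every geodesic $[y,o]$ in $\LL$. As $t$ increases, the loops $y_t$ trace an edge path from $y$ to a neighbor of $o$.
\end{fact}

It follows that $d(y,o)\le i(y,o)+1$, and that $\LL(W)$ is $O(1)$-quasi-convex. We write $\partial\LL(W)$ for its limit set in the Gromov boundary $\partial\LL$.

The simple geodesics leaving $\infty$ form a compact set under convergence of initial segments. Bavard and Walker describe $\partial\LL$ by cliques of high-filling rays, and we use their description in the following form.

\begin{fact}[Sections 2 and 5 of \cite{bw}, in particular Theorem 5.1.1 and its proof]\label{cliques}
There are pairwise disjoint nonempty compact sets $\Lambda(\xi)$ of simple geodesic rays leaving $\infty$, indexed by $\xi\in\partial\LL$, such that:
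\begin{enumerate}
\item Each ray in $\Lambda(\xi)$ crosses every loop. A simple geodesic leaving $\infty$ fails to cross it if and only if that geodesic is in $\Lambda(\xi)$.
\item If loops $y_n$ converge to $\xi$, then every subsequential limit of the geodesics $y_n$ is in $\Lambda(\xi)$.
\item For $\gamma\in\Lambda(\xi)$ and any base loop $o$, the unicorn loops of $\gamma$ and $o$ converge to $\xi$.
\end{enumerate}
\end{fact}

\subsection{Chains}

All chains have coefficients in $\mathbb Z/2$, and all chain maps preserve augmentation. A \emph{chain in $\LL$} is a simplicial chain whose simplices are arbitrary finite sets of loops. Thus any map $\LL\to\LL$ acts on chains in $\LL$.

We use the acyclic carrier theorem \cite[\S13]{munkres}. Suppose each basis element of a chain complex is assigned an acyclic complex, containing those assigned to the terms of its boundary. Then there is a chain map carried by this assignment, unique up to a carried chain homotopy. To define the map in degrees up to $k$, it is enough that the carriers be $(k-1)$-connected.

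\section{Supports of boundary points}\label{supports}

The rays in $\Lambda(\xi)$ may look quite different, but they all follow one geodesic. We say that a ray \emph{accumulates on} a geodesic $\lambda$ if it has arbitrarily late segments arbitrarily close to any compact segment of $\lambda$.

\begin{lemma}\label{leaf}
For each $\xi\in\partial\LL$ there is a simple, complete, non-closed geodesic $\lambda_\xi$ avoiding the cusp, such that:
\begin{enumerate}
\item Each ray in $\Lambda(\xi)$, and each half of $\lambda_\xi$, accumulates on $\lambda_\xi$.
\item A simple geodesic leaving $\infty$ that does not cross $\lambda_\xi$ is in $\Lambda(\xi)$. In particular $\lambda_\xi$ crosses every loop.
\item If $\xi\ne\eta$, then $\lambda_\xi$ crosses $\lambda_\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a base loop $o$. For $\gamma\in\Lambda(\xi)$, let $t(\gamma)$ be the infimum of the parameters at which $\gamma$ crosses $o$. It is finite because $\gamma$ does not return to the cusp. If some $\gamma'\in\Lambda(\xi)$ crossed $o$ at a parameter $t\le t(\gamma)$, the loop $\gamma'_t$ would be disjoint from $\gamma$. So the infimum is a number $t_\xi$ independent of $\gamma$, and is never attained.

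The strands of rays in $\Lambda(\xi)$ that cross $o$ near $o(t_\xi)$ are pairwise disjoint. They therefore converge to a single simple geodesic $\lambda_\xi$ through $o(t_\xi)$. It avoids the cusp, misses $o(-\infty,t_\xi)$, and does not cross $\gamma$. It is not closed, or else $\lambda_\xi\cup\beta_{t_\xi}$ would give a loop disjoint from $\gamma$. Let $r_\xi$ be the path following $\beta_{t_\xi}$ and then either half of $\lambda_\xi$. This path is simple and does not cross $\gamma$, so its geodesic representative is in $\Lambda(\xi)$. That representative is asymptotic to the chosen half, which proves (1).

Let $\gamma'$ be as in (2). If $\gamma'$ met $\beta_{t_\xi}$, the loop $\gamma'_{t_\xi}$ could be made disjoint from $r_\xi$. So $\gamma'$ does not cross $r_\xi$, and hence is in $\Lambda(\xi)$. For (3), assume $t_\xi\le t_\eta$. If the two leaves do not cross, then $r_\xi$ does not cross $\lambda_\eta$, and (2) gives $\xi=\eta$.
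\end{proof}

Write $y[0,\tau]$ for the initial segment of $y$ ending at length $\tau$ after $y$ leaves the cusp.

\begin{cor}\label{follow}
Given a compact segment $J\subseteq\lambda_\xi$ and $\epsilon>0$, there are $\tau$ and a neighborhood $U$ of $\xi$ such that the segments $y[0,\tau]$, for loops $y\in U$, are pairwise disjoint and each has a subsegment $\epsilon$-close to $J$.
\end{cor}
\begin{proof}
By compactness, one $\tau$ works for all rays of $\Lambda(\xi)$ with $\epsilon/2$ in place of $\epsilon$. Distinct rays of $\Lambda(\xi)$ are disjoint, and two geodesics from the cusp that closely follow one embedded initial segment are disjoint along it. Now apply Fact \ref{cliques}(2).
\end{proof}

Parts of the next lemma are close to results of Rasmussen \cite{rasmussen}. Witnesses are given geodesic boundary.

\begin{lemma}\label{support}
For a witness $Q$, we have $\xi\in\partial\LL(Q)$ if and only if $\lambda_\xi\subseteq Q$. If there is such a witness then there is a smallest one, the \emph{support} of $\xi$. Every witness with at least three holes is the support of some point.
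\end{lemma}
\begin{proof}
If $\xi\in\partial\LL(Q)$, then some ray in $\Lambda(\xi)$ is a limit of loops in $Q$, so $\lambda_\xi\subseteq Q$. Conversely, suppose $\lambda_\xi\subseteq Q$ and let $\gamma\in\Lambda(\xi)$. If $\gamma$ met $\partial Q$, the hat of the part of $\gamma$ before that point would not cross $\lambda_\xi$. So $\gamma\subseteq Q$, and Fact \ref{cliques}(3) with $o\in\LL(Q)$ gives $\xi\in\partial\LL(Q)$.

If $Q$ and $Q'$ both contain $\lambda_\xi$, then the component of $Q\cap Q'$ containing the cusp is a witness containing $\gamma$, and so $\lambda_\xi$. Hence a witness with the fewest holes is the smallest.

Finally, let $|P|\ge3$ and let $g$ be a pseudo-Anosov map of $P$, with attracting lamination $\mu$. Subsurface projection is coarsely Lipschitz from $\LL$ to the curve graph of $P$, so $g$ is loxodromic on $\LL$ \cite{mm1}. Let $\xi=\lim g^nx$, where $x\in\LL(P)$. A limit ray of the geodesics $g^nx$ lies in $P$ and does not cross $\mu$, so it is asymptotic to a leaf of $\mu$. Thus $\lambda_\xi$ is a leaf of $\mu$. As $\mu$ is minimal and fills $P$, the support of $\xi$ is $P$.
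\end{proof}

For a finite connected graph $\Gamma\subseteq\Sigma\cup\{\infty\}$, the components of $S^2\setminus\Gamma$ are open disks. We call those that meet $C$ the \emph{Cantor regions} of $\Gamma$.

\begin{lemma}\label{many}
Let $\xi\ne\eta$, and suppose no witness $Q$ with $|Q|\le k$ has $\xi,\eta\in\partial\LL(Q)$. Then there are crossing compact segments of $\lambda_\xi$ and $\lambda_\eta$ whose union has more than $k$ Cantor regions.
\end{lemma}
\begin{proof}
Exhaust both leaves by segments through a common point $q$, and let $\Gamma_n$ be the union of the $n$th segments. The complement of $\Gamma_n$ partitions $C\cup\{\infty\}$, and these partitions get finer. If the lemma fails they have at most $k+1$ parts, so we may assume they are all equal. Then the groups $\pi_1(\Gamma_n,q)$ all have the same image $H$ in $\pi_1(\Sigma,q)$. This is the fundamental group of the subsurface $S$ obtained by deleting a disk around each part, inside its component of $S^2\setminus\Gamma_0$.

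Let $\tilde\Gamma_n$ be the component of the preimage of $\Gamma_n$ through a fixed lift $\tilde q$ of $q$. Since the image is always $H$, every point of $\tilde\Gamma_n$ lying over $\Gamma_0$ is in $\tilde\Gamma_0$. By Lemma \ref{leaf}(1), each half of each leaf crosses $\Gamma_0$ infinitely often. Its lift at $\tilde q$ therefore returns infinitely often to $\tilde\Gamma_0$, and ends in the limit set of $H$. So both leaves lie in the geodesic representative of $S$. If $\infty$ shared its part with points of $C$, some loop would miss $S$, contrary to Lemma \ref{leaf}(2). Thus $S$ is a witness with at most $k$ holes, and Lemma \ref{support} gives a contradiction.
\end{proof}

\section{Coloring the loop graph}\label{coloring}

The graph $\LL$ has infinite asymptotic dimension \cite{ks}. Nevertheless, we will find a single coloring of $\LL$ by bounded sets that uses few colors wherever the direction toward a base loop lies in a small witness. The scheme follows the proof of Bell and Fujiwara \cite{bf} that curve graphs have finite asymptotic dimension.

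\begin{lemma}\label{disjoint}
Let $y\ne y'$ be loops. If $y_t$ is at distance more than $\delta+1$ from a geodesic $[y,y']$, then $e_t(y)$ and $e_t(y')$ are disjoint, and $d(y_t,y'_t)\le1$.
\end{lemma}
\begin{proof}
If the segments meet, follow $e_t(y')$ to its first point on $e_t(y)$ and return along $y$. This is a unicorn loop of $y$ and $y'$ that can be made disjoint from $y_t$, contradicting Fact \ref{unicorn}. Two disjoint segments can be closed up along $\beta_t$ disjointly.
\end{proof}

\begin{lemma}\label{inside}
Let $Q$ be a witness containing $\beta_t$, and let $x\in\LL(Q)$. If $y_t$ is at distance more than $\delta+6$ from a geodesic $[y,x]$, then $e_t(y)\subseteq Q$.
\end{lemma}
\begin{proof}
We may assume $y\ne x$. Choose $t'<t$ with $d(y_{t'},y_t)=5$. By Lemma \ref{disjoint}, $e_{t'}(y)$ is disjoint from $e_{t'}(x)$, and $d(x_{t'},x_t)\ge3$. The graph $\Gamma=\beta_t\cup e_{t'}(x)$ lies in $Q$ and contains both $x_t$ and $x_{t'}$. The interior of $e_t(y)$ lies in one component $\Omega$ of $S^2\setminus\Gamma$. If $\Omega$ met $C$, it would contain a loop disjoint from both $x_t$ and $x_{t'}$. So $\Omega$ contains no hole of $Q$, and $\Omega\subseteq Q$.
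\end{proof}

\begin{prop}\label{color}
For each $k$ there is a number $m(k)$ with the following property. For every loop $o$ and every $s\ge1$, there are $\ell=O(s)$ and a map $\kappa\colon\LL\to\LL$ moving each loop at most $\ell$, such that the following holds. Let $Q$ be a witness with $|Q|\le k$, and let $y$ be a loop. If the part of some geodesic $[y,o]$ within $\ell$ of $y$ lies in the $s$-neighborhood of $\LL(Q)$, then $\kappa$ takes at most $m(k)$ values on the ball of radius $s$ about $y$.
\end{prop}
\begin{proof}
Put $E=100(s+\delta)$ and $\ell=4E$, and write $\|y\|=d(o,y)$. If $\|y\|<3E$, let $\kappa(y)=o$. Otherwise define the \emph{level} of $y$ to be the multiple $n$ of $E$ with $\|y\|-2E<n\le\|y\|-E$. Let $t(y)$ be the least $t$ with $\|y_t\|=n$, and put $\kappa(y)=y_{t(y)}$. Fact \ref{unicorn} gives $d(y,\kappa(y))\le\ell$.

Let $y$ and $Q$ be as in the statement. At most two levels occur in the ball. It suffices to bound the number of values of $\kappa$ on a finite subset $Y$ of the ball whose elements all have the same level $n$. Choose $x,x'\in\LL(Q)$ within $s$ of the first and last points of the given part of $[y,o]$. Along a geodesic joining two points of $Y\cup\{x\}$ we have $\|\cdot\|\ge n+E/2$, and along $[o,x']$ we have $\|\cdot\|\le n-E/2$. So every loop $v$ with $n-2\le\|v\|\le n+2$ is more than $\delta+6$ from all these geodesics.

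Let $t$ be the least value of $t(\cdot)$ on $Y$. Applying Lemma \ref{disjoint} to a loop realizing this value shows that $n-1\le\|v_t\|\le n+1$ for all $v\in Y\cup\{x\}$. Applying it again shows that the segments $e_t(v)$ are pairwise disjoint.

We claim that they lie in $Q$. The unicorn loop following $x_t$ consists of an initial segment $b$ of $x$, and of the segment of $o$ up to its first point on $b$. The latter segment contains $\beta_t$. Apply Lemma \ref{inside} with base loop $x$, and with $b,o,x'$ in the roles of $\beta_t,y,x$. This gives $\beta_t\subseteq Q$. A second application, with base loop $o$, gives $e_t(v)\subseteq Q$ for all $v\in Y$.

Call two of these segments \emph{parallel} if, together with a subarc of $\beta_t$, they bound a triangle in $Q$ whose interior misses $\beta_t$. The number of parallel classes is bounded in terms of the Euler characteristic of $Q$. Geodesics form no bigons or half-bigons, so any strand of $o$ entering such a triangle runs from one segment to the other. Hence parallel segments $e_t(v)$ and $e_t(v')$ meet $o$ in the same pattern, and $v_u$ and $v'_u$ run through the same sequence of loops for $u\ge t$. By the choice of $t$, this gives $\kappa(v)=\kappa(v')$.
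\end{proof}

\section{Pushing chains into the Cantor set}\label{pushing}

A \emph{system of stems} over a finite complex $\KK$ is a simplicial map $r\colon\KK\to\mc R(W)$, for some holed subsurface $W$. It is \emph{separated} if distinct vertices are sent to stems ending on distinct holes.

Any system can be separated. Represent its stems by geodesics perpendicular to $\partial W$, using parallel copies for repeated stems. Then extend them disjointly inside the holes, to disjoint smaller disks. If $W_1$ is the complement of these disks, we get a separated system $r_1$ in $W_1$ with $\rho_Wr_1=r$.

Bavard \cite{bavard} bounds distances from below by constructing rays that force their neighbors to begin in a prescribed way. The next lemma does this for a whole complex at once.

\begin{lemma}\label{spiral}
Every finite complex $\KK$ has a subdivision $\KK'$ with the following property. For each separated system $r\colon\KK\to\mc R(W)$ there is a separated system $r'\colon\KK'\to\mc R(W')$, with each hole of $W'$ inside a hole of $W$, such that whenever a vertex $v$ of $\KK'$ lies in a simplex $\sigma$ of $\KK$:
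\begin{enumerate}
\item The hats of $r'(v)$ and $r(a)$ are at distance $O(1)$ for each $a\in\sigma$.
\item Every vertex of $\mc A(W')$ within distance $1$ of $r'(v)$ is sent into $r(\sigma)$ by $\rho_W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\KK'$ be the two-fold edgewise subdivision \cite{eg} of the barycentric subdivision of $\KK$. Its vertices are the pairs $(I,J)$ of simplices with $I\subseteq J$, and $(I,J)$ lies in $\sigma$ exactly when $J\subseteq\sigma$. Its simplices are the sets $\{(I_1,J_1),\dots,(I_q,J_q)\}$ with
\[I_1\subseteq\dots\subseteq I_q\subseteq J_1\subseteq\dots\subseteq J_q.\]
Choose an injective function $\mu$ from the vertices of $\KK'$ to $(0,1)$ that is increasing in both $I$ and $J$.

Represent the stems so that those of adjacent vertices are disjoint. Take polar coordinates on a small neighborhood $N$ of $\infty$ in which each $r(a)$ is radial, at distinct angles $\theta_a\in(0,2\pi)$. These angles order the vertices of $\KK$. Thicken the rest of $r(a)$ to a thin band $B_a$ running from $N$ to its hole $h_a$.

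For $v=(I,J)$, consider the spiral in $N$ whose radius at angle $\theta\ge-2\pi\mu(v)$ is a fixed small multiple of $\mu(v)+\theta/2\pi$. These spirals start at $\infty$ and are pairwise disjoint. Call $[0,2\pi]$ the first turn and $[2\pi,4\pi]$ the second. The stem $r'(v)$ follows the spiral, making an \emph{excursion} at angle $\theta_a$ for each $a\in I$ in the first turn, and for each $a\in J$ in the second. An excursion goes radially out to $B_a$, up the band, through $h_a$, and back down to rejoin the spiral. The excursions along $B_a$ are nested, in the order of the radii from which they start.

To specify what happens in $h_a$, cover $C\cap h_a$ by a row of disjoint disks, one more than the number of excursions. Let the $i$th excursion from the inside pass between the $i$th and $(i+1)$st disks. The last excursion of $r'(v)$, at the largest vertex of $J$, does not return: if it is the $i$th, it ends on the $(i+1)$st disk. These terminal disks are the holes of $W'$.

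Suppose $v=(I,J)$ and $v'=(I',J')$ are adjacent, with $\mu(v)<\mu(v')$. At any angle, reading outward, we see the strands before the first turn, then the first turns of $v$ and $v'$, and then their second turns. These make excursions for the increasing sets $\emptyset,I,I',J,J'$. So when one strand makes an excursion, every strand outside it does too. Only the bands for $J'$ are used, and they are disjoint. Hence the two stems are embedded and disjoint, and $r'$ is a separated system.

For $a\in J$, the stem $r'(v)$ crosses a thin neighborhood of $r(a)\cup B_a\cup h_a$ at most three times. This gives (1).

For (2), note that each returning excursion separates points of $C\cap h_a$, and that each arc of $r'(v)\cap W$ is essential. So $r'(v)$ is in minimal position with $\partial W$. Let $a_1$ be the least vertex of $I$. The part of $r'(v)$ between its first and second visits to $h_{a_1}$ goes once around $\infty$. Its arcs in $W$, together with arcs of $\partial W$, bound a polygon about $\infty$ inside $N\cup\bigcup_{a\in J}B_a$. The polygon contains no point of $C$. A loop or stem disjoint from $r'(v)$, put in minimal position with $\partial W$, starts in this polygon and must leave it through a side on some $\partial h_a$ with $a\in J$. Up to that point it is isotopic to $r(a)$. The same holds for $r'(v)$ itself.
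\end{proof}

Iterating the lemma pushes a complex arbitrarily far away. If we also thicken the complex by a simplex, Sperner's lemma lets us choose a slice that sees many colors.

\begin{prop}\label{push}
Given a finite complex $\KK$ and integers $m,j\ge1$, there is a finite complex $\KK^\sharp$, with subcomplexes $\sigma^\sharp$ increasing with the simplices $\sigma$ of $\KK$, that has the following property. Let $r\colon\KK\to\mc R(W)$ be a system of stems, and let $\kappa$ be a function on $\LL$ whose fibers have diameter at most $j$. Then there are a map $f$ from the vertices of $\KK^\sharp$ to $\LL$, sending simplices to sets of pairwise disjoint loops, and a chain map $G$ from $\KK$ to $\KK^\sharp$, with $G(\sigma)$ supported in $\sigma^\sharp$, such that:
\begin{enumerate}
\item If $v\in\sigma^\sharp$, then $f(v)$ is within $O(j)$ of the hat of each stem in $r(\sigma)$.
\item If $v\in\sigma^\sharp$ and $d(u,f(v))\le j$, then $\rho_W(u)\in r(\sigma)$.
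\item Each simplex of $G(\sigma)$ is a face of a simplex on which $\kappa\circ f$ takes more than $m$ values.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\KK_1$ be the standard triangulation of $\KK\times\Delta^m$. Send the vertex $(a,i)$ to $r(a)$ and separate this system, obtaining $r_1\colon\KK_1\to\mc R(W_1)$. Apply Lemma \ref{spiral} repeatedly to get systems $r_l\colon\KK_l\to\mc R(W_l)$. Let $\KK^\sharp=\KK_{j+2}$, let $\sigma^\sharp$ be the subdivision of $\sigma\times\Delta^m$, and let $f(v)$ be the hat of $r_{j+2}(v)$. Property (1) follows from Lemma \ref{spiral}(1).

Suppose a vertex $v$ of $\KK_l$ lies in a simplex $\tau$ of $\KK_1$. We claim that $\rho_{W_1}$ sends the ball of radius $l-1$ about $r_l(v)$ in $\mc A(W_l)$ into $r_1(\tau)$. This is trivial for $l=1$. For $l>1$, apply $\rho_{W_{l-1}}$ to a path of length $l-1$ starting at $r_l(v)$. By Lemma \ref{spiral}(2), its second vertex is sent to $r_{l-1}(v')$ for some $v'$ lying in $\tau$, and the claim follows by induction. Since $f(v)$ is adjacent to $r_{j+2}(v)$, we conclude that
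\[ v\text{ lies in }\tau\text{ and }d(u,f(v))\le j\quad\Longrightarrow\quad\rho_{W_1}(u)\in r_1(\tau). \tag{$*$}\]
This gives (2).

For each value of $\kappa\circ f$, choose a loop $u$ in the corresponding fiber of $\kappa$. By $(*)$, $\rho_{W_1}(u)=r_1(a,i)$ for a unique vertex $(a,i)$. Give the color $i$ to every vertex of $\KK^\sharp$ with this value of $\kappa\circ f$. By $(*)$ again, a vertex lying over a face of $\Delta^m$ gets a color from that face. Let $\nu$ be the $m$-cochain equal to $1$ on the simplices bearing all $m+1$ colors. It is a cocycle, and it vanishes over $\partial\Delta^m$. Order the vertices of $\KK^\sharp$ and define
\[G(\sigma)=\Sd(\sigma\times\Delta^m)\frown\nu,\]
where $\Sd$ denotes subdivision. The two properties of $\nu$ make $G$ commute with $\partial$, and Sperner's lemma says that it preserves augmentation. Each simplex of $G(\sigma)$ is a face of a simplex bearing all the colors, which gives (3).
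\end{proof}

It is important that $\KK^\sharp$ depends on neither $r$ nor $\kappa$.

\section{Spheres that link a witness}\label{linking}

Fix a witness $P$ with holes $h_1,\dots,h_k$, where $k\ge3$. The following complex plays the role of the complement of $\LL(P)$.

\begin{defn}
Let $\mc Y(P)$ be the simplicial complex whose simplices are the finite sets $\sigma$ of loops with $d(\sigma,\LL(P))>3\diam\sigma$.
\end{defn}

In each $h_i$ choose a disk $h_i'$ containing a proper subset of $C\cap h_i$, and an arc $\eta_i$ from a marked point of $\partial h_i$ to $h_i'$. Let $W$ be the subsurface with holes $h_i'$, and let $T_i$ be the Dehn twist about $\partial h_i$.

Let $\KK_P$ be the following complex. A vertex is a pair $(\alpha,\epsilon)$, where $\epsilon\in\{0,1\}$ and $\alpha$ is an isotopy class of arcs in $P$ from $\infty$ to a marked point. Vertices span a simplex if their arcs have disjoint interiors, and those whose arcs end on the same hole have the same $\epsilon$. For each $n$ we get a simplicial map
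\[r_n\colon\KK_P\to\mc R(W),\qquad r_n(\alpha,\epsilon)=T_i^{\epsilon n}(\alpha\eta_i)\quad\text{if $\alpha$ ends on $h_i$}.\]

A \emph{star} $S=(\alpha_1,\dots,\alpha_k)$ is a family of disjoint arcs as above, one to each hole. The $2k$ vertices $(\alpha_i,\epsilon)$ span an octahedral $(k-1)$-sphere $O_S\subseteq\KK_P$. Let $z_S$ be its fundamental cycle.

\begin{lemma}\label{slide}
Given $x_0,x_1\in\LL(P)$, there are stars $S_0$ and $S_1$, disjoint from $x_0$ and $x_1$ respectively, and a $k$-chain $w$ in $\KK_P$ with $\partial w=z_{S_0}+z_{S_1}$.
\end{lemma}
\begin{proof}
Cutting $P$ along a star $S$ leaves a polygon. Replacing $\alpha_i$ by a diagonal $\alpha_i'$ of this polygon, from $\infty$ to the same marked point, gives a new star $S'$. The sum of the $2^k$ simplices
\[\{(\alpha_1,\epsilon_1),\dots,(\alpha_k,\epsilon_k),(\alpha_i',\epsilon_i)\}\]
has boundary $z_S+z_{S'}$. These replacements include the Hurwitz moves, which connect any two stars up to twisting about $\partial P$. Every loop in $P$ is disjoint from some star, and such twisting preserves this.
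\end{proof}

\begin{lemma}\label{link}
Let $S$ be a star and $\KK\subseteq\KK_P$ a finite subcomplex containing $O_S$. Fix $m$, $j\ge3$, and $\kappa$, and let $f_n$ and $G_n$ be given by Proposition \ref{push} for $r_n$. Then every vertex of $\KK^\sharp$ is sent by $f_n$ to a loop at distance more than $j$ from $\LL(P)$. Moreover, for each $N$ and all sufficiently large $n$, the cycle $f_nG_nz_S$ does not bound any chain in $\mc Y(P)$ with at most $N$ vertices and with simplices of diameter at most $N$.
\end{lemma}
\begin{proof}
The first statement follows from Proposition \ref{push}(2).

For $y\notin\LL(P)$, let $i(y)$ be the index of the hole on which $\rho_P(y)$ ends. Suppose $u$ is a loop missing $h_{i(y)}$. Project $y$ and $u$ to the subsurface whose only hole is $h_{i(y)}$, and take hats. This fixes $u$, and sends $y$ to the hat of $\rho_P(y)$, which is in $\LL(P)$. Hence
\[d(y,\LL(P))\le3\,d(y,u).\]
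So if $y$ and $y'$ lie in a simplex of $\mc Y(P)$ and $i(y)=i(y')=i$, every loop on a geodesic from $y$ to $y'$ crosses $\partial h_i$.

Annular projection \cite[\S2.4]{mm2} assigns an integer twisting number $\tw_i(y)$ to each loop crossing $\partial h_i$. It changes by $O(1)$ between disjoint loops. We normalize it so that $\tw_i(y)=\epsilon n+O(1)$ whenever $\rho_W(y)=r_n(\alpha_i,\epsilon)$. For $y$ and $y'$ as above, we get $|\tw_i(y)-\tw_i(y')|=O(d(y,y'))$.

Suppose a chain as in the statement exists. Let $Y\subseteq\mc Y(P)$ be the union of its support with $f_n(\KK^\sharp)$. The number of vertices of $Y$ and the diameters of its simplices are bounded independently of $n$. So for large $n$ there is a number $b\in(n/3,2n/3)$ such that $\tw_i(y)$ and $\tw_i(y')$ are on the same side of $b$ whenever $y,y'\in Y$ are adjacent and $i(y)=i(y')=i$. Define $\Theta\colon Y\to O_S$ by $\Theta(y)=(\alpha_{i(y)},\epsilon)$, where $\epsilon=1$ if $\tw_{i(y)}(y)>b$ and $\epsilon=0$ otherwise. This map is simplicial.

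By Proposition \ref{push}(2), $\Theta f_n$ sends $\sigma^\sharp$ into $\sigma$ for each simplex $\sigma$ of $O_S$. By acyclic carriers, $\Theta f_nG_nz_S$ is homologous to $z_S$ in $O_S$, and so is not a boundary. This is a contradiction.
\end{proof}

\section{Collapsing one end of a chain}\label{collapsing}

Proposition \ref{push} applies only to chains of disjoint stems, and a quasi-isometry destroys disjointness. We now recover it by cutting loops at a barrier, in the spirit of Hatcher's surgery flow \cite{hatcher}. Throughout this section we fix $k$ and $s\ge1$. We also fix distinct points $\xi^-,\xi^+\in\partial\LL$ that do not both lie in $\partial\LL(Q)$ for any witness $Q$ with $|Q|\le k$.

\subsection{Gap loops}

By Lemma \ref{many}, there are segments $J^\pm\subseteq\lambda_{\xi^\pm}$ whose union has more than $k$ Cantor regions. We may assume that no endpoint of one is on the other. Let $B$ be a thin metric neighborhood of $J^-$, cut off by perpendiculars at the two ends. We take it thin enough that it is an embedded convex rectangle, and that each component of $J^+\cap B$ joins its two long sides.

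A \emph{pass} of a geodesic is a component of its intersection with $B$, and a \emph{crossing} is a pass joining the long sides. A pass meets $J^-$ at most once. Hence:
\begin{quote}
$(\dagger)$ If a pass is disjoint from two disjoint crossings and meets $J^-$ between them, then it is a crossing.
\end{quote}

A \emph{prefix} of a loop $y$ is an initial segment ending at the end of a crossing. Two crossings of a prefix $e$ that are consecutive along $J^-$ cut out an interval of $J^-$, called a \emph{gap}. By $(\dagger)$, the interior of a gap misses $e$. The associated \emph{gap loop} follows $e$ to the later of the two crossings, runs along the gap, and returns to $\infty$ parallel to $e$.

A gap loop is simple, and it is essential. To see the latter, lift $y$ to a vertical line in the upper half-plane. If the gap loop were inessential, this line would cross two lifts of $\lambda_{\xi^-}$ that differ by a horizontal translation, and those lifts would cross each other.

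Let $p(y)$ be the gap loop of the prefix of $y$ with two crossings. If $y$ has fewer than two crossings, let $p(y)=y$.

\begin{lemma}\label{gaps}
Two gap loops of the same prefix, or of consecutive prefixes of a loop, are at distance $O(1)$. The gap loops of the longest prefix of $y$ are within $O(1)$ of $y$. If the parts of $y$ and $y'$ defining $p(y)$ and $p(y')$ are disjoint, then $d(p(y),p(y'))=O(1)$. In particular $p$ is $O(1)$-Lipschitz.
\end{lemma}
\begin{proof}
In each case, each of the two loops consists of at most two subarcs of a fixed family of disjoint simple arcs, and at most one gap. After pushing parallel parts apart, they meet only near their corners and where the gap of one meets the other. By $(\dagger)$ there are $O(1)$ such points.
\end{proof}

\begin{lemma}\label{long}
There is a constant $s_1=s+O(1)$, with $s_1\ge s$, for which the following holds. Each loop $y$ with $d(y,p(y))>s_1$ has a \emph{long prefix}, with at least two crossings, such that:
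\begin{enumerate}
\item The long prefix has a gap loop within $s_1$ of $y$.
\item The long prefix contains every prefix $e$ of $y$ such that all gap loops of $e$ and of the shorter prefixes are at distance more than $s_1$ from $y$.
\item Distinct loops at distance at most $s$ have disjoint long prefixes.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s_0=s+O(1)$ be a constant to be fixed below. Define the long prefix to be the longest prefix such that all its gap loops, and all those of the shorter prefixes, are at distance more than $s_0$ from $y$. By Lemma \ref{gaps}, (1) and (2) hold with $s_1=s_0+O(1)$.

Suppose $d(y,y')\le s$ and the long prefixes $e$ and $e'$ meet. Let $e''$ be the part of $e'$ up to its first point on $e$, and let $u$ be the unicorn loop that follows $e''$ and returns along $e$. By Fact \ref{unicorn}, $u$ is within $s+\delta$ of both $y$ and $y'$.

Choose a gap $I$ of $e$. If $e''$ meets $I$ at most twice, then $u$ meets the gap loop of $I$ only $O(1)$ times. Otherwise, by $(\dagger)$, $e''$ contains two complete crossings through $I$. Then the longest prefix of $y'$ contained in $e''$ has a gap inside $I$. The interior of this gap misses $e$ and meets $e''$ at most once, so its gap loop meets $u$ only $O(1)$ times. Either way, a gap loop of a prefix inside $e$ or $e'$ is within $s+O(1)$ of both $y$ and $y'$. For a suitable $s_0$ this is a contradiction.
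\end{proof}

\subsection{From loops to stems}

By Corollary \ref{follow}, every loop in some neighborhood $U^-$ of $\xi^-$ has a pass joining the short sides of $B$. Being simple, such a loop has no crossings. Thus
\[p(y)=y\quad\text{for }y\in U^-.\]

The same corollary gives $\tau$ and a neighborhood $U^+$ of $\xi^+$ such that the segments $y[0,\tau]$, for $y\in U^+$, are pairwise disjoint, and each follows $J^+$ closely enough to cross $B$ wherever $J^+$ does. Call the longest prefix in $y[0,\tau]$ the \emph{short prefix} of $y$. By Lemma \ref{gaps},
\[\diam p(U^+)=O(1).\]
Prefixes of length at most $\tau$ produce only finitely many gap loops. So after shrinking $U^+$, each $y\in U^+$ has a long prefix, which contains its short prefix. We may also assume that $U^-$ and $U^+$ are disjoint.

\begin{defn}
A loop $y$ is \emph{deep} if either $y\in U^+$, or else $d(y,p(y))>s_1$ and there is no witness $Q$ with $|Q|\le k$ such that $\LL(Q)$ contains both $p(y)$ and a loop within $s_1$ of $y$.
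\end{defn}

\begin{prop}\label{stems}
Let $\mc D$ be a finite complex of dimension at most $k$ whose vertices are deep loops. Suppose each simplex either has diameter at most $s$ or lies in $U^+$. Then there are a system of stems $r\colon\KK\to\mc R(W)$ and a chain map $F$ from $\mc D$ to $\KK$ such that:
\begin{enumerate}
\item The number of vertices of $\KK$ is bounded in terms of $k$ and the number of vertices of $\mc D$.
\item For each vertex $a$ of $F(\sigma)$, the hat of $r(a)$ is within $O(1)$ of $p(y)$ for some $y\in\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
For a vertex $y$, let $e(y)$ be its short prefix if $y\in U^+$, and its long prefix otherwise. Adjacent vertices have disjoint prefixes.

We first straighten these arcs inside $B$. Each pass that is not a crossing cuts off an arc of $\partial B$; for a pass joining the short sides, we use the arc containing the top side. Disjoint passes cut off nested or disjoint arcs. So we can push all these passes close to $\partial B$, and route all crossings straight through a small closed disk $X$ in the middle of $B$, keeping disjoint prefixes disjoint. We cut off each $e(y)$ where it last leaves $X$. For a simplex $\sigma$, put
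\[\Gamma(\sigma)=X\cup\bigcup_{y\in\sigma}e(y).\]

Each $\Gamma(y)$, and hence each $\Gamma(\sigma)$, has more than $k$ Cantor regions. For $y\in U^+$ this holds because, ignoring free ends, $\Gamma(y)$ contains a thickened copy of $J^-\cup J^+$. For any other vertex, deleting a disk around the part of $C$ in each Cantor region gives a witness containing all gap loops of the prefixes in $e(y)$. It has more than $k$ holes, by Lemma \ref{long}(1) and because $y$ is deep.

Choose a small disk in each Cantor region of the union of all the $\Gamma(y)$, and let $W$ have these disks as holes. A \emph{spoke for $\sigma$} is an arc in $W$ from $\partial X$ to $\partial W$ that misses the $e(y)$ for $y\in\sigma$, and meets $X$ only at its starting point. Let $\mc S(\sigma)$ be the complex of finite sets of disjoint spokes for $\sigma$. It decreases as $\sigma$ increases.

The arcs making up $\Gamma(\sigma)\setminus X$ are disjoint and each has an end on $X$. So every complementary region is adjacent to $X$, and every Cantor region contains a spoke. Thus $\mc S(\sigma)$ is a join of at least $k+1$ nonempty complexes. Any cycle of dimension less than $k$ in it bounds in the subjoin spanned by its own vertices and at most $k+1$ more. By acyclic carriers there is a chain map $F_2$ from the barycentric subdivision of $\mc D$ to chains of spokes, carrying each flag $(\sigma_0\subset\dots\subset\sigma_d)$ into $\mc S(\sigma_0)$. The number of spokes it uses is bounded as in (1).

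Choosing a vertex in each simplex defines a simplicial map $F_1$ from the barycentric subdivision to $\mc D$. Compose subdivision with the Alexander--Whitney diagonal and $F_1\otimes F_2$:
\[(\sigma_0,\dots,\sigma_d)\longmapsto\sum_iF_1(\sigma_0,\dots,\sigma_i)\otimes F_2(\sigma_i,\dots,\sigma_d).\]
This is a chain map. Its values are sums of terms $A\otimes A'$, with $A$ a simplex of $\mc D$ and $A'$ a simplex of $\mc S(A)$.

For such a term we define a complex $\KK(A,A')$. Its vertices are the pairs $(y,b)$ with $y\in A$ and $b\in A'$. Each pair determines a chord of $X$, from the point where $e(y)$ first reaches $X$ to the starting point of $b$. A set of pairs spans a simplex if no two of their chords cross; shared endpoints are allowed. Some chord joins two points that are consecutive on $\partial X$ among all these endpoints. It crosses no other chord, so $\KK(A,A')$ is a cone. Let $\KK$ be the union of the $\KK(A,A')$ over the terms that occur, for all flags, and over their faces. Acyclic carriers now give the chain map $F$, and (1) holds.

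Finally, let $r(y,b)$ be the stem that follows $e(y)$ to $X$, then the chord, and then $b$. The stems of a simplex become disjoint after taking parallel copies of their shared parts. Since $b$ and its hole miss $e(y)$, the hat of $r(y,b)$ meets $p(y)$ only $O(1)$ times. This gives (2).
\end{proof}

\section{The rigidity theorem}\label{rigidity}

Let $\phi\colon\LL\to\LL$ be a $K$-quasi-isometry with quasi-inverse $\psi$. We use the same letters for the induced maps of $\partial\LL$.

\subsection{Witnesses are preserved}

\begin{prop}\label{key}
Let $P$ be a witness with $|P|=k\ge3$, and let $\xi_0,\xi_1\in\partial\LL(P)$ be distinct. Then there is a witness $Q$ with $|Q|\le k$ and $\phi(\xi_0),\phi(\xi_1)\in\partial\LL(Q)$.
\end{prop}
\begin{proof}
Suppose not. We will fill the cycles of Lemma \ref{link} by chains of bounded size.

\emph{Constants.} Apply Section \ref{collapsing} with $\xi^-=\phi(\xi_0)$, $\xi^+=\phi(\xi_1)$, and $s=2K$, obtaining $p$, $U^\pm$, and $s_1$. Put $m=m(k)$ and $Z=\phi(\LL(P))$, which is quasi-convex. Fix $o\in\LL(P)$. We take two colorings from Proposition \ref{color}: the coloring $\kappa_1$ has base $o$ and radius $8K+O(1)$, and $\kappa_2$ has base $\phi(o)$ and radius $s_1+O(1)$. The $O(1)$ terms are large compared with the constants of hyperbolicity and of quasi-convexity of witnesses. Let $\ell_2$ be the constant $\ell$ for $\kappa_2$, and let $j_1$ bound the diameters of the fibers of $\kappa_1\psi$.

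Next choose $R$ very large compared with $K$, $s_1$, $j_1$, $\ell_2$, and the quasi-convexity constant of $Z$. Choose $j_2\ge10K$ bounding the diameters of the fibers of $\kappa_2\phi$, and so large that $d(y,\LL(P))>j_2$ implies $d(\phi(y),Z)>R$. Last, choose $x_0,x_1\in\LL(P)$ so close to $\xi_0,\xi_1$ that the balls of radius $O(j_2)$ about them are sent by $\phi$ into $U^-$ and $U^+$ respectively.

\emph{The chain.} Take $S_0$, $S_1$, and $w$ from Lemma \ref{slide}, and a finite subcomplex of $\KK_P$ containing them. For each $n$, apply Proposition \ref{push} to $r_n$ on this subcomplex, with $m$, $j_2$, and $\kappa_2\phi$. Put
\[\zeta_0=\phi f_nG_nz_{S_0},\qquad\zeta_1=\phi f_nG_nz_{S_1},\qquad\omega=\phi f_nG_nw.\]
Then $\partial\omega=\zeta_0+\zeta_1$, the cycle $\zeta_0$ lies in $U^-$, and $\zeta_1$ lies in $U^+$. The simplices of $\omega$ have diameter at most $s$. Each vertex $y$ of $\omega$ has $d(y,Z)>R$, and by Proposition \ref{push}(3), $\kappa_2$ takes more than $m$ values on the ball of radius $s$ about $y$.

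Add to $\omega$ the cone on $\zeta_1$ from one of its vertices. This gives a $k$-chain $\omega^+$ with $\partial\omega^+=\zeta_0$. The image under $p$ of each of its simplices has diameter $O(s)$. Call a simplex of $\omega^+$ \emph{inner} if $p$ sends one of its vertices within $R/2$ of $Z$. Write $\omega^+=\omega_{\mathrm{in}}+\omega_{\mathrm{out}}$ accordingly, and let $\mc D$ be the complex of inner simplices and their faces.

\emph{The vertices of $\mc D$ are deep.} Let $y$ be a vertex of $\mc D$. Then $d(p(y),Z)\le R/2+O(s)$, so $d(y,p(y))>s_1$; in particular $y\notin U^-$. Suppose $y$ is not deep. Then there is a witness $Q$ with $|Q|\le k$ such that a geodesic $[y,p(y)]$ lies within $s_1+O(1)$ of $\LL(Q)$. By quasi-convexity, a geodesic $[p(y),\phi(o)]$ stays within $2R/3$ of $Z$. The first $\ell_2$ steps of $[y,\phi(o)]$ stay at distance at least $R-\ell_2$ from $Z$. By thinness of triangles they lie near $[y,p(y)]$, and so within $s_1+O(1)$ of $\LL(Q)$. By Proposition \ref{color}, $\kappa_2$ takes at most $m$ values on the ball of radius $s$ about $y$, a contradiction.

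\emph{The filling.} Apply Proposition \ref{stems} to $\mc D$. Then apply Proposition \ref{push} to the resulting system of stems, with $m$, $j_1$, and $\kappa_1\psi$. The composite $\Psi=fGF$ is a chain map from $\mc D$ to chains in $\LL$, and $\Psi(\sigma)$ lies within $O(j_1)$ of $p(\sigma)$. By acyclic carriers, using full simplices, there is a chain homotopy $H$ between $p$ and $\Psi$ on $\mc D$, with $H(\sigma)$ also within $O(j_1)$ of $p(\sigma)$ and using no new vertices. Put $u=\partial\omega_{\mathrm{in}}$ and
\[\Omega=p(\omega_{\mathrm{out}})+H(u)+\Psi(\omega_{\mathrm{in}}).\]
Since $\partial\omega_{\mathrm{out}}=\zeta_0+u$ and $p(\zeta_0)=\zeta_0$, we have $\partial\Omega=\zeta_0$.

We claim that $\psi(\Omega)$ is a chain in $\mc Y(P)$. No simplex of $\zeta_0$ is in $\mc D$, so each simplex of $u$ is a face of a simplex of $\omega_{\mathrm{out}}$. Hence the simplices of $p(\omega_{\mathrm{out}})$ and $H(u)$ have diameter $O(j_1+s)$ and are at distance at least $R/2-O(j_1)$ from $Z$. By the choice of $R$, their images under $\psi$ are in $\mc Y(P)$.

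A simplex $\sigma$ of $\Psi(\omega_{\mathrm{in}})$ is contained in a set $\tau$ of pairwise disjoint loops on which $\kappa_1\psi$ takes more than $m$ values. We have $\diam\psi(\tau)\le2K$. If $\psi(\sigma)$ came within $6K$ of $\LL(P)$, then $\psi(\tau)$ would lie in the ball of radius $8K$ about some $x\in\LL(P)$. But $[x,o]$ stays within $O(1)$ of $\LL(P)$, so $\kappa_1$ takes at most $m$ values on that ball. Thus $d(\psi(\sigma),\LL(P))>6K$, which proves the claim.

Finally, $\psi\phi$ moves points at most $K$, and $j_2\ge10K$. So the prism between $f_nG_nz_{S_0}$ and $\psi(\zeta_0)$ lies in $\mc Y(P)$. Adding it to $\psi(\Omega)$ gives a chain in $\mc Y(P)$ with boundary $f_nG_nz_{S_0}$. The number of vertices of $\omega^+$ is bounded independently of $n$. By Propositions \ref{stems} and \ref{push}, the same holds for the number of vertices of this filling, and the diameters of its simplices are bounded too. For large $n$ this contradicts Lemma \ref{link}.
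\end{proof}

Let $\mc P$ be the set of witnesses with at least three holes, ordered by inclusion.

\begin{theorem}\label{witnesses}
There is an automorphism $\Phi$ of the poset $\mc P$, preserving the number of holes, such that $\phi(\partial\LL(P))=\partial\LL(\Phi(P))$ for all $P\in\mc P$.
\end{theorem}
\begin{proof}
By Lemma \ref{support}, choose $\xi$ with support $P$. By Proposition \ref{key}, $\phi(\xi)$ has a support $P'$ with $|P'|\le|P|$. A witness with two holes contains only one loop, so $|P'|\ge3$. Applying the proposition to $\psi$ and $P'$ gives $|P|\le|P'|$.

For any other $\eta\in\partial\LL(P)$, the proposition gives a witness $Q$ with $|Q|\le|P'|$ whose boundary contains $\phi(\xi)$ and $\phi(\eta)$. This $Q$ contains $P'$, so it equals $P'$. Thus $\phi(\partial\LL(P))\subseteq\partial\LL(P')$, and by symmetry equality holds. Put $\Phi(P)=P'$. By Lemma \ref{support}, $P\subseteq P_1$ if and only if $\partial\LL(P)\subseteq\partial\LL(P_1)$, so $\Phi$ is an automorphism.
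\end{proof}

\subsection{Finding the mapping class}

\begin{lemma}\label{poset}
Every automorphism $\Phi$ of $\mc P$ is induced by a unique element of $\MCG^\pm(\Sigma)$.
\end{lemma}
\begin{proof}
The immediate successors of $P$ are obtained by splitting one hole into two. Let $P_1\ne P_2$ be two of them. If they split different holes, doing both splittings gives a witness $P_3$ with interval $[P,P_3]=\{P,P_1,P_2,P_3\}$. If they split the same hole, any common upper bound $P_3$ splits that hole into at least three, and $[P,P_3]$ is infinite. So the order determines which successors split the same hole, and $\Phi$ induces a bijection $\Phi_P$ from the holes of $P$ to those of $\Phi(P)$.

Suppose $P_1$ splits a hole other than $h$. Taking $P_2$ to split $h$ and considering the interval above shows that $\Phi_{P_1}(h)=\Phi_P(h)$. Any two witnesses having $h$ as a hole reach a common upper bound by splitting other holes. Hence $\Phi_P(h)$ does not depend on $P$, and we get a bijection of the set of disks, again written $\Phi$.

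A disk $h'$ is properly contained in $h$ exactly when there are $P\subseteq P_1$ in $\mc P$ such that $h$ is the only hole of $P$ that is not a hole of $P_1$, and $h'$ is a hole of $P_1$ but not of $P$. So $\Phi$ preserves nesting. Disjoint disks that do not cover $C$ are holes of a common element of $\mc P$, so their images are disjoint. If $h$ and $h'$ are disjoint and cover $C$, it follows that $\Phi(h')$ is disjoint from every disk properly contained in $\Phi(h)$. These disks fill $\Phi(h)$, so $\partial\Phi(h')$ does not cross $\partial\Phi(h)$.

The same applies to $\Phi^{-1}$. Thus $\Phi$ determines an automorphism of the curve graph, and Fact \ref{ivanov} finishes the proof.
\end{proof}

\begin{theorem}\label{main}
For every $K$ there is a constant $D$ such that every $K$-quasi-isometry $\phi\colon\LL\to\LL$ is within distance $D$ of an element of $\MCG^\pm(\Sigma)$. No other element is at bounded distance from $\phi$.
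\end{theorem}
\begin{proof}
Let $g\in\MCG^\pm(\Sigma)$ induce the automorphism of Theorem \ref{witnesses}. Any element at bounded distance from $\phi$ acts as $\phi$ does on $\partial\LL$, and so equals $g$ by Lemma \ref{poset}. Replacing $\phi$ by $g^{-1}\phi$, we may assume $\phi$ preserves every $\partial\LL(P)$.

All pairs $(P,x)$ with $|P|=3$ and $x\in\LL(P)$ are equivalent under homeomorphisms of $\Sigma$. So each such $x$ lies on a bi-infinite quasi-geodesic in $\LL(P)$ with universal constants. The image of this quasi-geodesic has both ends in $\partial\LL(P)$. By the Morse lemma and quasi-convexity, $d(\phi(x),\LL(P))\le r$ for some $r$ depending only on $K$.

Now let $x$ be any loop, and let $h_1$ and $h_2$ be the holes of the two-holed witness containing it. Let $P_i$ be obtained by splitting $h_i$ into two. Choose $y_i\in\LL(P_i)$ within $r$ of $\phi(x)$. The loop $y_2$ misses $h_1$, so it stays in the two-holed witness until it meets $h_2$. Hence the hat of $\rho_{P_1}(y_2)$ is $x$. Since $\rho_{P_1}(y_1)=y_1$, we get $d(y_1,x)\le2\,d(y_1,y_2)\le4r$. Therefore $d(\phi(x),x)\le5r$.
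\end{proof}

\subsection{Some consequences of rigidity}

\begin{cor}\label{qigroup}
The quasi-isometry groups of the loop graph, the ray graph, and $\MCG(\Sigma)$ are all isomorphic to $\MCG^\pm(\Sigma)$. Every quasi-isometry of $\MCG(\Sigma)$ is at bounded distance from conjugation by a unique extended mapping class.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Fact \ref{model}. The orbit map turns conjugation by $g$ into the action of $g$, up to bounded error, since $d(gfg^{-1}x,gfx)=d(g^{-1}x,x)$.
\end{proof}

\begin{cor}\label{polish}
Let $H$ be a Polish group with a coarsely bounded generating set. If $H$ is quasi-isometric to $\MCG(\Sigma)$, then there is a continuous homomorphism $H\to\MCG^\pm(\Sigma)$ that is a quasi-isometry. In particular its kernel is coarsely bounded.
\end{cor}
\begin{proof}
Let $q\colon H\to\LL$ be a quasi-isometry with quasi-inverse $\bar q$. The group $H$ has a coarsely bounded identity neighborhood \cite{rosendal}, and so has a countable partition into uniformly bounded Borel sets. We may take $q$ to be constant on these sets.

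The maps $x\mapsto q(h\,\bar q(x))$, for $h\in H$, are quasi-isometries of $\LL$ with uniform constants. By Theorem \ref{main}, each is within a fixed distance $D$ of a unique $\pi(h)\in\MCG^\pm(\Sigma)$, and uniqueness makes $\pi$ a homomorphism. The graph of $\pi$ is defined by the countably many Borel conditions $d(q(h\,\bar q(x)),gx)\le D$. So $\pi$ is Borel, and therefore continuous \cite[Theorems 14.12 and 9.10]{kechris}. For a fixed loop $x$, the map $h\mapsto\pi(h)x$ is at bounded distance from $q$. By Fact \ref{model}, $\pi$ is a quasi-isometry.
\end{proof}

\end{document}
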